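\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CM}{\overline{\mathcal{M}}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\del}{\partial}
\newcommand{\stm}[2]{\par\medskip\noindent{\bf #1:} {\it #2}\par\medskip}
\newcommand{\pf}[1]{\par\noindent{\it #1:} }
\newcommand{\epf}{$\square$\par\medskip}

\title{Semisimple quantum hierarchies of\\ double ramification type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Buryak and Rossi attach to every cohomological field theory a system of
commuting quantum Hamiltonians, all of which are produced from a single one by a
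recursion. Buryak, Dubrovin, Gu\'er\'e and Rossi took this recursion as the
definition of a hierarchy of double ramification type. On the basis of
computations in low order they suggested that in rank one the dispersionless
quantum hierarchies of this type correspond bijectively to cohomological field
theories. We prove this to all orders, and we prove it in every rank for
semisimple hierarchies. It suffices that the first four steps of the recursion
can be carried out. The proof rewrites the linearized recursion in terms of free
fermions, where it becomes a divisibility problem for polynomials.
\end{abstract}

\maketitle
\tableofcontents

\section*{Summary}

The double ramification hierarchy was introduced by Buryak in [B] and quantized
by Buryak and Rossi in [BR1]; see [BR3] for an introduction to the subject. Its
input is a cohomological field theory (CohFT) $\Omega$. Its Hamiltonians are
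elements of a Weyl algebra, obtained by integrating $\Omega$ and powers of a
cotangent line class over cycles of branched covers of the cylinder. For the
trivial theory and without dispersion one gets the quantum Hopf hierarchy, which
is the system of descendant Hamiltonians of the circle in symplectic field
theory ([E], [R], [D]).

It is shown in [BR1] that one Hamiltonian $H=H_\Omega$ generates all densities
$G_{\alpha,d}$ of the hierarchy through the recursion
\begin{equation}\label{rec}
 \del_x(D-1)\,G_{\alpha,d+1}=\frac1\hbar\,[G_{\alpha,d},H],\qquad
 G_{\alpha,-1}=\eta_{\alpha\beta}u^\beta ,
\end{equation}
where $D$ is a grading operator. This equation makes no reference to curves. It
is a strong condition on $H$, because at each step the right-hand side has to be
a total derivative. In [BDGR] a Hamiltonian is said to be of {\it double
ramification type} if the recursion can be solved and a string equation holds,
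and it is proved that it then generates a quantum integrable hierarchy. The same
paper determines the Hamiltonians of this type in rank one and without
dispersion up to order $\hbar^3$. They all come from Hodge classes to that
order, and the authors suggest that they are in one-to-one correspondence with
the CohFTs of rank one. To our knowledge this has remained open, and no
classification has been known in higher rank.

We call a Hamiltonian {\it semisimple} if its classical cubic term is the
structure tensor of a semisimple Frobenius algebra. In rank one this is
automatic. The functionals $\int u^\alpha dx$ are central and play no role in
(\ref{rec}). Their linear combinations are called {\it Casimirs}.

\stm{Theorem}{The assignment $\Omega\mapsto H_\Omega$ is a bijection from the
semisimple CohFTs with unit onto the semisimple dispersionless quantum
Hamiltonians of double ramification type modulo Casimirs. Moreover, a semisimple
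Hamiltonian which satisfies the string equation is of double ramification type
as soon as (\ref{rec}) can be solved for $G_{\alpha,0},\dots,G_{\alpha,3}$.}

The case of rank one is the correspondence proposed in [BDGR].

\stm{Corollary}{Up to a Casimir, every dispersionless quantum deformation of
double ramification type of the Hopf Hamiltonian $\int u^3/6\,dx$ is the
Hamiltonian of the CohFT $\exp(\sum_{l\ge1}s_l\ch_{2l-1})$ for a unique sequence
of complex numbers $s_l$. Here $\ch$ is the Chern character of the Hodge
bundle.}

We also find a list of coefficients of $H$ which can be prescribed freely and
determine all the others (Corollary 1.4). Hamiltonians which depend on a
dispersion parameter $\varepsilon$ are covered by extending the coefficients of
the CohFT.

\stm{Theorem}{Every semisimple quantum Hamiltonian of double ramification type
which is a power series in $\varepsilon^2$ and $\hbar$ is, up to a Casimir,
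obtained from a unique CohFT with coefficients in $\IC[\mu]$ by the substitution
$\mu=\varepsilon^2/i\hbar$.}

The proof is a comparison of two dimensions. To lowest order in the grading $D$
a semisimple hierarchy consists of $N$ uncoupled quantum Hopf hierarchies. At
each higher order $j$, Givental's action on CohFTs supplies $N(N-1)/2$ new
parameters, and $N$ more if $j$ is odd. We show that the recursion allows no
others. The Hopf densities are quadratic in free fermions, as in the work of
Okounkov and Pandharipande [OP] on descendants and branched covers, and this
turns the linearized recursion into an identity between polynomials. A term
which couples different copies has to be divisible by a high power of the energy
difference, or of one of its factors. A term within a single copy has to be a
harmonic polynomial, and if it involves three or more particles it also has to
be divisible by the energy difference. Only two-particle terms survive, and
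there are exactly as many as required.

The fermionic form of the Hopf Hamiltonians is used in [R] and [D], and quartic
expressions in fermions are used in [IR] to study the first dispersive
correction of quantum KdV. The principle that an additional conservation law
forces an interaction to vanish on the resonance locus goes back to [ZS]. The
Hodge universality conjecture of [DLYZ] and its relatives discussed in [BR2] are
the analogous questions for classical hierarchies. We neither use nor address
them, and we say nothing about the non-semisimple case.

Section one contains the definitions, the results we quote, and the precise
statements. Section two contains the proofs. We linearize the recursion in 2.1,
pass to fermions in 2.2, bound the number of solutions in 2.3, and compare with
Givental's action in 2.4.

\section{Quantum hierarchies of double ramification type}

\subsection{The Weyl algebra and the recursion}
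Let $V$ be a complex vector space of dimension $N$ with a nondegenerate
symmetric form $\eta$, a basis $(e_\alpha)$ and a distinguished vector
$\one=\one^\alpha e_\alpha$. Repeated Greek indices are summed. The ring of
quantum differential polynomials is
\[
 \cA=\IC[[u^\alpha]]\,[u^\alpha_s:s\ge1]\,[[\hbar]],\qquad
 u^\alpha_0=u^\alpha,\quad \del_xu^\alpha_s=u^\alpha_{s+1}.
\]
We write $\cA^{\le0}$ for the elements in which every monomial multiplying
$\hbar^g$ contains at most $2g$ derivatives, and we put
\[
 D=2\hbar\frac{\del}{\del\hbar}
   +\sum_{s\ge0}u^\alpha_s\frac{\del}{\del u^\alpha_s}.
\]
The substitution $u^\alpha=\sum_{k\in\IZ}p^\alpha_ke^{ikx}$ turns $A\in\cA$ into
a series $\sum_kA[k]e^{ikx}$. The zero mode $A[0]$, taken modulo constants, is
the {\it local functional} $\int A\,dx$. Let $\Lambda^{\le0}$ be the space of
local functionals with a density in $\cA^{\le0}$.

Series in the $p^\alpha_k$ are regarded as elements of the Weyl algebra with
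relations
\[
 [p^\alpha_k,p^\beta_l]=i\hbar\,k\,\eta^{\alpha\beta}\delta_{k+l,0},
\]
normally ordered so that the $p^\alpha_k$ with $k>0$ stand on the right. The
commutator $[A,H]$ of a differential polynomial with a local functional is again
a differential polynomial, and it is divisible by $\hbar$ ([BR1]). The operation
$\frac1\hbar[\cdot,\cdot]$ lowers the total $D$-degree by two, and
\begin{equation}\label{var}
 \frac1\hbar[\eta_{\alpha\beta}u^\beta,H]=\del_x\frac{\delta H}{\delta u^\alpha}.
\end{equation}
A {\it Casimir} is a linear combination of the $\int u^\alpha dx=p_0^\alpha$
with coefficients in $\IC[[\hbar]]$. We write $H\equiv H'$ if $H-H'$ is a
Casimir.

\stm{Definition 1.1}{A Hamiltonian $H\in\Lambda^{\le0}$ is of {\rm double
ramification type} if
\begin{itemize}
\item[(a)] there are $G_{\alpha,d}\in\cA^{\le0}$, $1\le\alpha\le N$, $d\ge-1$,
which satisfy (\ref{rec}) for all $d\ge-1$;
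\item[(b)] the string equation
$\one^\alpha\,\del H/\del u^\alpha=\int\frac12\eta_{\alpha\beta}u^\alpha
u^\beta dx$ holds.
\end{itemize}}

The definition in [BDGR] includes a further normalization, which we will not
need. Omitting it can only enlarge the class to be classified.

By (\ref{var}) the first step of the recursion says that $(D-1)G_{\alpha,0}$
equals $\delta H/\delta u^\alpha$ up to a constant. The left-hand side has no
component of $D$-degree one, so $H$ has no component of $D$-degree two. Hence
\[
 H\equiv\int\tfrac16c_{\alpha\beta\gamma}u^\alpha u^\beta u^\gamma dx
        +(\text{terms of $D$-degree at least }4)
\]
with a symmetric tensor $c$. It defines a commutative product on $V$ by
$\eta(v\cdot v',v'')=c(v,v',v'')$, and by (b) the vector $\one$ is a unit.

\stm{Definition 1.2}{The Hamiltonian $H$ is {\rm semisimple} if $V$ has an
orthonormal basis $e_1,\dots,e_N$ with $e_a\cdot e_c=\delta_{ac}\nu_ae_a$ and all
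$\nu_a\ne0$.}

In the semisimple case we always use such a basis, with Latin indices. We then
have $\one=\sum_a\nu_a^{-1}e_a$, and the cubic term of $H$ is
\[
 H^{(0)}=\sum_a\nu_a\int\frac{(u^a)^3}{6}\,dx .
\]

\subsection{Cohomological field theories}
A CohFT with unit on $(V,\eta,\one)$ is a system of $S_n$-equivariant maps
$\Omega_{g,n}:V^{\otimes n}\to H^{\rm even}(\CM_{g,n},\IC)$ which satisfy the
gluing and unit axioms, see [P]. Its part of cohomological degree zero is a
topological field theory $\omega$, and $\Omega$ is called semisimple if the
Frobenius algebra of $\omega$ is. In a basis as above,
$\omega_{g,n}(e_a,\dots,e_a)=\nu_a^{2g-2+n}$, and $\omega_{g,n}$ vanishes on all
other tuples of basis vectors.

For integers $k_1,\dots,k_n$ with sum zero let $\DR_g(k_1,\dots,k_n)$ be the
double ramification cycle in $\CM_{g,n}$. It has complex dimension $2g-3+n$, it
is the fundamental class for $g=0$, and it is a polynomial of degree at most
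$2g$ in the $k_i$ (see [S]). Put
\begin{equation}\label{HOmega}
 H_\Omega=\sum_{\substack{g\ge0,\ n\ge1\\ 2g-2+n>0}}
 \frac{(2g-2+n)(i\hbar)^g}{n!}\sum_{\sum k_l=0}
 \Big(\int_{\DR_g(k_1,\dots,k_n)}\Omega_{g,n}(e_{\alpha_1},\dots,e_{\alpha_n})\Big)
 \prod_{l=1}^np^{\alpha_l}_{k_l}.
\end{equation}
This is the Hamiltonian $\overline G_{1,1}$ of [BR1] at $\varepsilon=0$. Its
cubic tensor $c$ is $\omega_{0,3}$.

\stm{Theorem ([BR1])}{For every CohFT with unit, $H_\Omega$ lies in
$\Lambda^{\le0}$ and satisfies conditions (a) and (b) of Definition 1.1.}

An {\it $R$-matrix} is a series $R(z)\in1+z\End(V)[[z]]$ with $R(z)R^*(-z)=1$,
where the star denotes the adjoint for $\eta$. Givental's action [G], in the
unit-preserving form of [PPZ], produces from $R$ and $\omega$ a CohFT with unit
$R.\omega$ whose topological part is $\omega$.

\stm{Theorem ([T], see also [P])}{Every semisimple CohFT with unit and with
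topological part $\omega$ equals $R.\omega$ for a unique $R$-matrix.}

We need three facts about the Hodge bundle. The first is Mumford's formula (see
[FP]). For odd $j$,
\begin{equation}\label{mumford}
 \frac{(j+1)!}{B_{j+1}}\ch_j=\kappa_j-\sum_{l=1}^n\psi_l^j
 +\frac12\sum_\xi\xi_*\Big(\frac{\psi'^{\,j}+\psi''^{\,j}}{\psi'+\psi''}\Big).
\end{equation}
Here $B_{j+1}$ is a Bernoulli number, $\xi$ runs over the gluing maps onto the
boundary divisors with ordered branches, and $\psi',\psi''$ are the cotangent
line classes at the node. The other two facts are, for $g\ge1$,
\begin{equation}\label{hodge}
 \ch_{2g-1}=\frac{(-1)^{g-1}}{(2g-1)!}\lambda_g\lambda_{g-1}
 \ \text{ on }\CM_{g,n},\qquad
 \int_{\DR_g(k,-k)}\lambda_g\lambda_{g-1}=\frac{|B_{2g}|}{2g\,(2g)!}\,k^{2g},
\end{equation}
see [FP] for the first and [CMW], [B] for the second. We use only that the
constants in these formulas are nonzero.

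\subsection{Classification statement}

\stm{Theorem 1.3}{Let $H\in\Lambda^{\le0}$ be semisimple and satisfy the string
equation. Then the following are equivalent.
\begin{itemize}
\item[(i)] There are $G_{a,d}\in\cA^{\le0}$, $-1\le d\le3$, which satisfy
(\ref{rec}) for $-1\le d\le2$.
\item[(ii)] $H$ is of double ramification type.
\item[(iii)] $H\equiv H_\Omega$ for a CohFT with unit $\Omega$ on
$(V,\eta,\one)$.
\end{itemize}
The CohFT in (iii) is semisimple and unique.}

For $N=1$ and $\eta(\one,\one)=1$ the $R$-matrices are the exponentials of odd
power series. By (\ref{mumford}) the theories $R.\omega$ are then the classes
$\exp(\sum s_l\ch_{2l-1})$, which gives the corollary in the summary.

We call the following coefficients of $H$ its {\it parameters of order $j$},
where $j\ge1$:
\begin{itemize}
\item the coefficients of $\int u^c(u^a)^{j+2}dx$ for $a<c$;
\item if $j=2g-1$ is odd, also the coefficients of
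$(i\hbar)^g\int(u^a_g)^2dx$ for all $a$.
\end{itemize}
The second kind is well defined, since the $\int(u^a_s)^2dx$ with $s\ge0$ form a
basis of the quadratic functionals in $u^a$. The parameters of order $j$ belong
to the component of $H$ of $D$-degree $j+3$, and their number is
\[
 n_j=\frac{N(N+1)}2\ \text{ for odd }j,\qquad
 n_j=\frac{N(N-1)}2\ \text{ for even }j .
\]

\stm{Corollary 1.4}{Fix a semisimple cubic term $H^{(0)}$. For arbitrary values
of the parameters of all orders there is a Hamiltonian of double ramification
type with this cubic term and these parameters. It is unique up to a Casimir.}

To include dispersion, replace $\cA$ by $\cA[[\varepsilon^2]]$, allow at most
$2g+2h$ derivatives in the coefficient of $\hbar^g\varepsilon^{2h}$, add
$\varepsilon\,\del/\del\varepsilon$ to $D$, and let the coefficients of Casimirs
depend on $\varepsilon^2$. Definitions 1.1 and 1.2 are otherwise unchanged.

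\stm{Theorem 1.5}{Let $H$ be a semisimple Hamiltonian of double ramification
type with dispersion. Then there is a unique CohFT with unit $\Omega(\mu)$, with
coefficients in $\IC[\mu]$ and with topological part independent of $\mu$, such
that $H$ and $H_{\Omega(\mu)}|_{\mu=\varepsilon^2/i\hbar}$ agree up to multiples
of the $\int u^adx$.}

\noindent{\bf Remark:} The dispersive hierarchy which [BR1] attaches to a complex
CohFT $\Omega$ corresponds to
$\Omega(\mu)=\Omega\cdot\sum_l(-\mu)^l\lambda_l$. Other families do occur. For
instance $\exp(\mu\ch_3)$ has degree at most $g$ in $\mu$ in genus $g$, because
$\ch_3$ vanishes for $g\le1$ and is pulled back from $\CM_g$ for $g\ge2$. The
substitution therefore creates no negative powers of $\hbar$. As
$D(\varepsilon^2/\hbar)=0$, the result is of double ramification type.

\section{Deformations of the quantum Hopf hierarchy}

Throughout this section we fix $\nu_1,\dots,\nu_N$, and with them $H^{(0)}$ and
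$\omega$.

\subsection{The linearized recursion}
An element which is homogeneous for $D$ can be recovered from its value at
$i\hbar=1$. We will therefore split everything into homogeneous components and
then set $i\hbar=1$, so that $[p^a_k,p^c_l]=k\,\delta_{ac}\delta_{k+l,0}$. From
now on a {\it density} is an element of the polynomial ring $\IC[u^a_s]$. We give
$u^a_s$ the {\it weight} $s+1$, and we say that a functional has weight at most
$w$ if it has a density of weight at most $w$. An element of $\cA^{\le0}$ of
$D$-degree $w$ becomes a density of weight at most $w$.

\stm{Definition 2.1}{A {\rm graded solution} is a sequence of functionals
$H^{(j)}$, $j\ge0$, of weight at most $j+3$ and starting with the given
$H^{(0)}$, for which there are densities $G^{(j)}_{a,d}$, $-1\le d\le3$, with
the following properties. First, $G^{(0)}_{a,-1}=u^a$ and $G^{(j)}_{a,-1}=0$ for
$j\ge1$. Second,
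\begin{equation}\label{graded}
 (d+2+j)\,k\,G^{(j)}_{a,d+1}[k]=\sum_{l=0}^j\big[G^{(l)}_{a,d}[k],H^{(j-l)}\big]
 \qquad(k\in\IZ,\ -1\le d\le2).
\end{equation}
Third, $\sum_a\nu_a^{-1}G^{(j)}_{a,0}[0]$ is a constant for $j\ge1$.}

\stm{Lemma 2.2}{Let $H$ have cubic term $H^{(0)}$ and satisfy the string
equation and condition (i) of Theorem 1.3. For $j\ge1$ let $H^{(j)}$ be its
component of $D$-degree $j+3$ at $i\hbar=1$. Then $(H^{(j)})$ is a graded
solution. The same holds with dispersion if $\varepsilon^2$ is set equal to any
complex number.}

\pf{Proof} Casimirs in $H$ and constants in $G_{a,d}$ drop out of (\ref{rec}),
so we discard them. Suppose that for some $d\ge0$ the density $G_{a,d}$ has a
component $\sum_c\gamma_cu^c$ of $D$-degree one. Replacing $G_{a,d'}$ by
$G_{a,d'}-\sum_c\gamma_cG_{c,d'-d-1}$ for all $d'\ge d$ removes this component
and preserves (\ref{rec}). We do this successively for $d=0,1,2,3$.

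The kernel of $\del_x$ consists of the constants. By induction on $d$ it follows
that $G_{a,d}$ now has only components of $D$-degree at least $d+2$. Let
$G^{(j)}_{a,d}$ be the component of degree $d+2+j$. On the $k$-th mode $\del_x$
acts by $ik$, and $1/\hbar=i$. So (\ref{graded}) is the component of (\ref{rec})
of degree $d+3+j$. By (\ref{var}) we have
$(j+1)G^{(j)}_{a,0}[0]=\del H^{(j)}/\del u^a$ up to a constant, and the third
property follows from the string equation. The argument with dispersion is
identical. \epf

The densities $E_{a,d}=G^{(0)}_{a,d}$ are determined by $H^{(0)}$ up to
constants.

\stm{Definition 2.3}{For $j\ge1$ let $\cT_j$ be the vector space, taken modulo
Casimirs, of functionals $F$ of weight at most $j+3$ for which there are
densities $X_{a,d}$, $-1\le d\le3$, such that $X_{a,-1}=0$,
\begin{equation}\label{lin}
 (d+2+j)\,k\,X_{a,d+1}[k]=\big[X_{a,d}[k],H^{(0)}\big]+\big[E_{a,d}[k],F\big]
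 \qquad(k\in\IZ,\ -1\le d\le2),
\end{equation}
and $\sum_a\nu_a^{-1}X_{a,0}[0]$ is a constant.}

\stm{Lemma 2.4}{If two graded solutions agree modulo Casimirs in all orders
$l<j$, then their difference in order $j$ lies in $\cT_j$.}

\pf{Proof} Equation (\ref{graded}) determines the densities of order $l$, up to
constants, from $H^{(0)},\dots,H^{(l)}$ modulo Casimirs. So the densities of the
two solutions agree up to constants for $l<j$. Subtracting the two equations of
order $j$ gives (\ref{lin}). \epf

The main step in the proof of the theorems is the following bound, which we
prove in 2.3.

\stm{Proposition 2.5}{For every $j\ge1$ we have $\dim\cT_j\le n_j$.}

\subsection{Densities and fermionic symbols}
Let $\cF$ be the infinite wedge space, with all charges included (see [OP]). It
carries operators $\phi_r,\phi^*_r$ for $r\in\IZ+\frac12$, whose only nonzero
anticommutators are $\phi_r\phi_r^*+\phi_r^*\phi_r=1$. The vacuum is annihilated
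by $\phi_r$ for $r<0$ and by $\phi_r^*$ for $r>0$, and colons denote the
corresponding normal order. We let $p^a_k$ act on the $a$-th factor of
$\cF^{\otimes N}$ by
\[
 p_k=\sum_{s-r=k}:\!\phi_r\phi_s^*\!:\,.
\]
The modes of densities then act on $\cF^{\otimes N}$, compatibly with
commutators. Each charge sector is a bosonic Fock space and $(p_0^a)$ takes all
values in $\IZ^N$, so a mode is determined by the operator it defines. We call
$a$ the {\it colour} of the $a$-th factor.

A {\it type} is a vector $\bb=(b_1,\dots,b_N)$ of nonnegative integers. We think
of it as a set of $b=|\bb|=\sum_ab_a$ particles, of which $b_a$ have colour $a$.
Write $I_a\subset\{1,\dots,b\}$ for the particles of colour $a$. For
$r,s\in(\IZ+\frac12)^b$ let $\Phi_\bb(r;s)$ be the operator which acts on the
$a$-th factor as $:\!\prod_{l\in I_a}\phi_{r_l}\phi^*_{s_l}\!:$, for every $a$.
A function of $(r;s)$ is called {\it skew} if for each $a$ it is alternating in
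the $r_l$ with $l\in I_a$, and also in the $s_l$ with $l\in I_a$. We put
\[
 k(r;s)=\sum_l(s_l-r_l),\qquad
 Q(r;s)=\frac12\sum_a\nu_a\sum_{l\in I_a}(s_l^2-r_l^2),
\]
and we denote by $K_\bb\subset\IC^{2b}$ the hyperplane $k(r;s)=0$.

Skew coefficients in an expansion $\sum f_\bb(r;s)\Phi_\bb(r;s)$ are determined
by the operator. Indeed, if they are not all zero, choose a monomial with
nonzero coefficient whose set of annihilation operators is minimal. The operator
does not vanish on the basis vector whose excitations are exactly those removed
by this set.

\stm{Lemma 2.6}{For a density $A$ of weight at most $w$ there are unique skew
polynomials $f_\bb$, of degree at most $w-|\bb|$, such that for all $k\in\IZ$
\[
 A[k]=\sum_\bb\ \sum_{k(r;s)=k}f_\bb(r;s)\,\Phi_\bb(r;s).
\]}

\pf{Proof} It suffices to treat one colour, since a monomial is a product of
monomials in the separate colours. Put $z=e^{-ix}$ and
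$J(z)=\sum p_kz^{-k-1}$. Then $u=zJ(z)$, and $u_m$ is a linear combination of
the $z^{l+1}\del_z^lJ(z)$ with $l\le m$. Therefore
$A=\sum_{m\le w}z^mY(v_m,z)$, where $v_m$ is a vector of conformal weight $m$ in
the Heisenberg vertex algebra.

By the boson-fermion correspondence ([K], Chapter 5), this vertex algebra is the
charge zero part of the vertex algebra generated by the fields
$\phi(z)=\sum\phi_rz^{r-1/2}$ and $\phi^*(z)=\sum\phi_s^*z^{-s-1/2}$, both of
conformal weight $\frac12$. So $Y(v_m,z)$ is a linear combination of normally
ordered products of $b$ derivatives of $\phi$ and $b$ derivatives of $\phi^*$,
with $m-b$ differentiations in total. Multiplied by $z^m$, such a product is
$\sum f(r;s)\Phi_b(r;s)z^{-k(r;s)}$ for a polynomial $f$ of degree $m-b$. It
remains to skew-symmetrize $f$. Uniqueness was shown above. \epf

We call the $f_\bb$ the {\it symbols} of $A$. The symbols of the functional
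$\int A\,dx$ are the restrictions of the $f_\bb$ to $K_\bb$, for $\bb\ne0$. They
depend only on the functional, because the half-integer points are Zariski dense
in $K_\bb$.

\stm{Lemma 2.7}{Let $A$ be a density with symbols $x_\bb$. Then $[A[k],H^{(0)}]$
has the coefficients $Qx_\bb$. Apart from a constant, $E_{a,d}$ has a single
nonzero symbol. It belongs to one particle of colour $a$ and equals
\[
 \sigma_{a,d}(r,s)=\frac1{(d+1)!}\Big(\nu_a\,\frac{r+s}2\Big)^{d+1}.
\]}

\pf{Proof} Up to a multiple of $p_0$ and a constant, $\int u^3/6\,dx$ acts on
$\cF$ as $\frac12\sum_rr^2:\!\phi_r\phi_r^*\!:$, see [OP], [R], [D]. This gives
the first claim. For the second, (\ref{graded}) with $j=0$ now says that the
symbols of $E_{a,d+1}$ are those of $E_{a,d}$ multiplied by
$Q/((d+2)k(r;s))$. The symbol of $u^a$ is $1$, and for one particle of colour
$a$ we have $Q/k=\nu_a(r+s)/2$. \epf

We can now translate (\ref{lin}). We write $k$ also for the linear function
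$k(r;s)$, and $\delta_l$ for the $l$-th unit vector of $\IC^b$.

\stm{Lemma 2.8}{Let $F$ and $X_{a,d}$ be as in Definition 2.3. Assume that all
symbols of $F$ with more than $b$ particles vanish, where $b\ge1$. Fix a type
$\bb$ with $|\bb|=b$, and let $f$ and $x_{a,d}$ be the symbols of this type of
$F$ and $X_{a,d}$. Then for $-1\le d\le2$ the polynomial identity
\begin{equation}\label{symb}
 (d+2+j)\,k\,x_{a,d+1}=Q\,x_{a,d}+T_{a,d}
\end{equation}
holds on $\IC^{2b}$, where
\begin{equation}\label{T}
 T_{a,d}=\frac{\nu_a^{d+1}}{(d+1)!}\sum_{l\in I_a}
 \Big(\big(r_l+\tfrac k2\big)^{d+1}f(r+k\delta_l;s)
     -\big(s_l-\tfrac k2\big)^{d+1}f(r;s-k\delta_l)\Big).
\end{equation}}

\pf{Proof} Note first that the arguments of $f$ in (\ref{T}) lie in $K_\bb$. Fix
an integer $k$ and compute $[E_{a,d}[k],F]$ by Wick's theorem. The terms without
contractions cancel. Double contractions involve only finitely many terms of
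$E_{a,d}[k]$, and they lower the number of particles. By our assumption on $F$
they do not contribute to the type $\bb$.

Single contractions preserve the type. They act on one fermion of colour $a$ at
a time, according to
\[
 [E_{a,d}[k],\phi_{r+k}]=\sigma_{a,d}(r,r+k)\,\phi_r,\qquad
 [E_{a,d}[k],\phi^*_{s-k}]=-\sigma_{a,d}(s-k,s)\,\phi^*_s .
\]
Thus the coefficient of $\Phi_\bb(r;s)$ is the skew function $T_{a,d}$. Together
with Lemma 2.7 this proves (\ref{symb}) at all half-integer points, and hence
everywhere. \epf

\subsection{Solving the linearized recursion}
We keep the assumptions and the notation of Lemma 2.8. By Lemma 2.6,
\begin{equation}\label{deg}
 \deg f\le j+3-b .
\end{equation}
Put
\[
 P_{a,m}=\sum_{l\in I_a}(s_l^m-r_l^m),\qquad
 \del_a=\sum_{l\in I_a}\Big(\frac{\del}{\del r_l}+\frac{\del}{\del s_l}\Big).
\]
The vector field $\del_a$ is tangent to $K=K_\bb$, and
$\del_aQ=\nu_aP_{a,1}$. For $d=-1$, Taylor expansion of (\ref{T}) gives
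\begin{equation}\label{x0}
 (j+1)\,x_{a,0}=\del_af\quad\text{on }K .
\end{equation}
For $d=0,1,2$ the left-hand side of (\ref{symb}) vanishes on $K$, so that
\begin{equation}\label{cond}
 Q\,x_{a,d}=\frac{\nu_a^{d+1}}{(d+1)!}\,P_{a,d+1}\,f\quad\text{on }K .
\end{equation}
The restriction of $Q$ to the hyperplane $K$ has rank at least $2b-2$. It is
therefore irreducible for $b\ge3$.

\stm{Lemma 2.9}{Assume that at least two colours occur in $\bb$. If $b\ge3$,
then $f=0$. If $b=2$ and the two particles have colours $a$ and $c$, then $f$ is
a constant multiple of $L^{j+1}$, where
$L=\frac12\nu_a(r_1+s_1)-\frac12\nu_c(r_2+s_2)$.}

\pf{Proof} We work in the ring of polynomials on $K$ and assume $f\neq0$. Let
$a$ be a colour which occurs. Since another colour occurs too, the linear form
$\del_aQ=\nu_aP_{a,1}$ is nonzero on $K$. From (\ref{x0}) and (\ref{cond}) with
$d=0$ we get
\[
 Q\,\del_af=(j+1)\,f\,\del_aQ .
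\]
Let $Q=\pi Q'$, where $\pi$ is irreducible and does not divide $\del_aQ$. Write
$f=\pi^mf'$ with $\pi\nmid f'$. Dividing the last equation by $\pi^m$ and
reducing modulo $\pi$, where $\del_aQ$ is congruent to $Q'\del_a\pi$, we find
that $\pi$ divides $(m-j-1)f'\del_aQ$. Hence $m=j+1$.

For $b\ge3$ take $\pi=Q$. Then $\deg f\ge2j+2$, which contradicts (\ref{deg}).
For $b=2$ we have $Q=(s_1-r_1)L$ on $K$, and we take $\pi=L$. Then $L^{j+1}$
divides $f$, while $\deg f\le j+1$. \epf

\stm{Lemma 2.10}{Assume that all particles of $\bb$ have the same colour. If
$b=1$, then $f$ is constant. If $b\ge3$, or if $b=2$ and $j$ is even, then
$f=0$. If $b=2$ and $j$ is odd, then $f$ is a constant multiple of
\[
 (r_1-r_2+s_1-s_2)^{j+1}-(r_1-r_2-s_1+s_2)^{j+1}.
\]}

\pf{Proof} Let $a$ be the colour. For $c\ne a$ we have $T_{c,-1}=0$ and hence
$x_{c,0}=0$. The last condition in Definition 2.3 then shows that $x_{a,0}$
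vanishes on $K$, so $\del_af=0$ by (\ref{x0}). This settles the case $b=1$.

Let $b\ge2$. After dividing $x_{a,d}$ by $\nu_a^d$ we may assume $\nu_a=1$, and
we drop the index $a$. The hyperplane $K$ is the direct sum of
\[
 U=\Big\{\sum r_l=\sum s_l=0\Big\}
\]
and the line in the direction of $\del$. Since $\del f=0$, we can extend $f$ to
a polynomial on $\IC^{2b}$ which is invariant under adding a common constant to
all $r_l$, and also under adding a common constant to all $s_l$. Put
\[
 \Delta=\sum_l\Big(\frac{\del^2}{\del r_l^2}-\frac{\del^2}{\del s_l^2}\Big),
 \qquad
 \Theta=\sum_l\Big(r_l\frac{\del}{\del r_l}+s_l\frac{\del}{\del s_l}\Big).
\]
Taylor expansion of (\ref{T}) gives
\[
 T_{-1}=\frac{k^2}2\Delta f+O(k^3),\qquad T_0=k\,(\Theta+b-1)f+O(k^2).
\]
From (\ref{symb}) for $d=-1$ and $d=0$ we obtain
\[
 (j+2)\,x_1=\frac{Q\,\Delta f}{2(j+1)}+(\Theta+b-1)f\quad\text{on }K .
\]
As $Q=P_2/2$ is nonzero on $K$, equation (\ref{cond}) with $d=1$ says that
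$x_1=f$ on $K$. Therefore
\begin{equation}\label{key}
 (j+3-b-\Theta)\,f=\frac{Q\,\Delta f}{2(j+1)}\quad\text{on }U .
\end{equation}

The space $U$ has dimension $2b-2$. On it $\Theta$ acts as the Euler operator,
and $\Delta$ as the Laplacian of the nondegenerate quadratic form $-2Q$. The
polynomials on $U$ form the direct sum of the spaces $Q^m\mathcal H_t$ for
$m,t\ge0$, where $\mathcal H_t$ consists of the homogeneous polynomials of
degree $t$ killed by $\Delta$. On $Q^m\mathcal H_t$ the operator $Q\Delta$ is
multiplication by $-2m(b-2+m+t)$. If $f$ has a nonzero component in this space,
then (\ref{key}) yields
\[
 j+3-b-(2m+t)=-\frac{m(b-2+m+t)}{j+1}.
\]
The left-hand side is nonnegative by (\ref{deg}), and the right-hand side is
negative unless $m=0$. We conclude that $f|_U\in\mathcal H_{j+3-b}$.

Let $b\ge3$. By (\ref{cond}) with $d=2$, the irreducible polynomial $Q$ divides
$P_3f$ on $K$. It does not divide $P_3$, since at $r=(1,5,6,0,\dots,0)$,
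$s=(2,3,7,0,\dots,0)$ we have $P_1=P_2=0$ and $P_3=36$. So $Q$ divides $f$. A
harmonic polynomial divisible by $Q$ is zero by the direct sum decomposition
above. Hence $f|_U=0$, and so $f=0$.

For $b=2$ use the coordinates $y=r_1-r_2$ and $y'=s_1-s_2$ on $U$. The space
$\mathcal H_{j+1}$ is spanned by $(y+y')^{j+1}$ and $(y-y')^{j+1}$. Being skew,
$f$ is odd in $y'$, so it is a multiple of $(y+y')^{j+1}-(y-y')^{j+1}$. It must
also be odd in $y$, and this polynomial is odd in $y$ only for odd $j$. \epf

\pf{Proof of Proposition 2.5} Let $F$ represent an element of $\cT_j$. Apply
Lemmas 2.9 and 2.10 with $b$ equal to the largest number of particles in a
nonzero symbol of $F$. They show that $b\le2$. They also show that the
two-particle symbols of $F$ lie in a fixed space of dimension $n_j$: there is
one dimension for each pair of distinct colours and, for odd $j$, one for each
colour. If the two-particle symbols vanish, then Lemma 2.10 with $b=1$ shows
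that the one-particle symbols are constant, which means that $F$ is a Casimir.
So $\cT_j$ embeds into a space of dimension $n_j$. \epf

\subsection{Givental's action and the proof of the theorems}
Let $\mathfrak r_j$ be the space of $\rho\in\End(V)$ with
$\rho^*=(-1)^{j+1}\rho$. It has dimension $n_j$, and $\exp(\rho z^j)$ is an
$R$-matrix for $\rho\in\mathfrak r_j$. By the theorem from [BR1] and Lemma 2.2,
every $R$-matrix gives a graded solution $(H_R^{(j)})$, namely that of
$H_{R.\omega}$. The functional $H_R^{(j)}$ collects the terms of (\ref{HOmega})
with $2g-3+n=j$, so it involves only the part of $R.\omega$ of complex degree
$j$.

\stm{Lemma 2.11}{There is a linear isomorphism $F_j:\mathfrak r_j\to\cT_j$ such
that for every $R$-matrix $R$, every $\rho\in\mathfrak r_j$ and
$R'=R\exp(\rho z^j)$ we have
\[
 H^{(l)}_{R'}=H^{(l)}_R\ \text{ for }l<j,\qquad
 H^{(j)}_{R'}\equiv H^{(j)}_R+F_j(\rho).
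\]
The parameters of order $j$ are linear coordinates on $\cT_j$.}

\pf{Proof} The class $R.\omega$ is a sum over stable graphs ([PPZ]). It has
$R^{-1}(\psi)$ at the legs, the bivector
\[
 \frac{1-R^{-1}(\psi')\otimes R^{-1}(\psi'')}{\psi'+\psi''}\sum_ae_a\otimes e_a
\]
at the edges, and $\psi\,(1-R^{-1}(\psi))\one$ at additional points which are
forgotten. In this sum the coefficient of $z^l$ in $R^{-1}$ always contributes
$l$ to the complex degree. Since $R'^{-1}=R^{-1}-\rho z^j+O(z^{j+1})$, the
theories $R'.\omega$ and $R.\omega$ agree in degrees below $j$. In degree $j$
their difference, evaluated on $v_1,\dots,v_n$, is
\begin{equation}\label{inf}
\begin{split}
 &\kappa_j\,\omega_{g,n+1}(v_1,\dots,v_n,\rho\one)
 -\sum_{l=1}^n\psi_l^j\,\omega_{g,n}(v_1,\dots,\rho v_l,\dots,v_n)\\
 &\qquad+\frac12\sum_\xi\xi_*\Big(
 \frac{\psi'^{\,j}-(-\psi'')^j}{\psi'+\psi''}
 \sum_a\omega_\xi(v_1,\dots,v_n;\rho e_a,e_a)\Big).
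\end{split}
\end{equation}
Here $\omega_\xi$ is the product of the values of $\omega$ on the components of
the normalized curve, with the last two arguments placed at the branches of the
node. The class (\ref{inf}) is linear in $\rho$ and independent of $R$.
Inserting it into (\ref{HOmega}) defines $F_j(\rho)$, which lies in $\cT_j$ by
Lemma 2.4.

Suppose that all parameters of order $j$ of $F_j(\rho)$ vanish. Take $g=0$,
$n=j+3$ and $(v_1,\dots,v_n)=(e_c,e_a,\dots,e_a)$ with $a<c$. Recall that
$\omega$ vanishes on tuples containing two different basis vectors. This kills
the first term of (\ref{inf}) and the terms with $\psi_l$ for $l\ge2$. It also
kills the boundary terms, because the component carrying the first marked point
carries a second marked point. As $\int_{\CM_{0,j+3}}\psi_1^j=1$, the integral
of (\ref{inf}) is $-\nu_a^{j+1}\eta(\rho e_c,e_a)$. Up to a nonzero factor this
is the coefficient of $\int u^c(u^a)^{j+2}dx$. Since $\rho^*=\pm\rho$, it
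follows that $\rho$ is diagonal. For even $j$ this means $\rho=0$.

Let $j=2g-1$ and $\rho e_a=\rho_ae_a$. By (\ref{mumford}), the class (\ref{inf})
on $\CM_{g,2}$ with $v_1=v_2=e_a$ is a nonzero multiple of $\rho_a\ch_{2g-1}$.
By (\ref{hodge}), the coefficient of $\int(u_g^a)^2dx=\sum_kk^{2g}p^a_kp^a_{-k}$
in $F_j(\rho)$ is then a nonzero multiple of $\rho_a$. So again $\rho=0$.

Thus the composition of $F_j$ with the parameter map $\cT_j\to\IC^{n_j}$ is
injective. We have $\dim\mathfrak r_j=n_j$, and $\dim\cT_j\le n_j$ by
Proposition 2.5. Hence both maps are isomorphisms. \epf

\stm{Proposition 2.12}{For every graded solution $(H^{(j)})$ there is a unique
$R$-matrix with $H^{(j)}\equiv H_R^{(j)}$ for all $j$. If a family of graded
solutions depends polynomially on a parameter $\mu$ in each order, then so does
each coefficient of $R$.}

\pf{Proof} Start with $R_0=1$. Suppose that $R_{j-1}$ reproduces the given
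solution modulo Casimirs in all orders below $j$. By Lemmas 2.4 and 2.11 we can
put
\[
 \rho_j=F_j^{-1}\big(H^{(j)}-H^{(j)}_{R_{j-1}}\big),\qquad
 R_j=R_{j-1}\exp(\rho_jz^j).
\]
Then $R_j$ reproduces the solution up to order $j$. The $R_j$ converge
$z$-adically to an $R$-matrix as required. Since $F_j$ does not depend on $\mu$,
each step preserves polynomial dependence on $\mu$.

Let $R\ne R'$ be $R$-matrices, and write $R^{-1}R'=1+\rho z^j+O(z^{j+1})$ with
$\rho\ne0$. Then $\rho\in\mathfrak r_j$. As $H^{(j)}_{R'}$ depends only on $R'$
modulo $z^{j+1}$, Lemma 2.11 gives $H^{(j)}_{R'}-H^{(j)}_R\equiv F_j(\rho)$,
which is not a Casimir. This proves uniqueness. \epf

\pf{Proof of Theorem 1.3} The theorem from [BR1] shows that (iii) implies (ii),
and (ii) obviously implies (i). Assume (i). Lemma 2.2 and Proposition 2.12 give
an $R$-matrix such that the homogeneous components of $H$ and $H_{R.\omega}$
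agree modulo Casimirs at $i\hbar=1$. By homogeneity $H\equiv H_{R.\omega}$,
which is (iii).

If $H\equiv H_\Omega$, then comparing cubic terms shows that the topological
part of $\Omega$ is $\omega$. So $\Omega$ is semisimple, and by the theorem from
[T] it has the form $R'.\omega$. Proposition 2.12 gives $R'=R$. \epf

\pf{Proof of Corollary 1.4} By Lemma 2.11 we can choose $\rho_1,\rho_2,\dots$
successively so that the Hamiltonian of
$R=\exp(\rho_1z)\exp(\rho_2z^2)\cdots$ has the prescribed parameters. Suppose
that two Hamiltonians with the same parameters agree modulo Casimirs below order
$j$. Their difference in order $j$ is an element of $\cT_j$ whose coordinates
vanish, so they agree modulo Casimirs in order $j$ as well. \epf

\pf{Proof of Theorem 1.5} Setting $i\hbar=1$ and $\varepsilon^2=\mu$ in the
homogeneous components of $H$ gives, by Lemma 2.2, a family of graded solutions
which is polynomial in $\mu$ in each order. Proposition 2.12 provides an
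$R$-matrix with coefficients in $\IC[\mu]$, and we put $\Omega(\mu)=R.\omega$.

The ratio $\varepsilon^2/i\hbar$ has $D$-degree zero. So the components of
$D$-degree $j+3$ of $H$ and of $H_{\Omega(\mu)}|_{\mu=\varepsilon^2/i\hbar}$
agree at $i\hbar=1$ for every $\varepsilon$, up to multiples of the
$\int u^adx$. By homogeneity they agree for every $\hbar$. Uniqueness follows by
applying the theorem from [T] and Proposition 2.12 at each value of $\mu$. \epf

\end{document}
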